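\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
Turning all the vectors of a planar polynomial vector field of degree $d$ through a common random angle gives a random field of the same degree. We study the expected number of its limit cycles in the whole plane.

We prove that this number is $O(d^2\log^6 d)$, uniformly in the field, and that the exponent $2$ cannot be lowered. The same bound follows for every ensemble invariant under such rotations, for instance for independent identically distributed centered Gaussian components with arbitrary covariance. This answers the averaged form of Smale's thirteenth problem, with the optimal exponent.
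\end{abstract}

\title[The average number of limit cycles]{The average number of limit cycles of a rotated polynomial vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Limit cycles, the isolated periodic orbits of a planar flow, go back to Poincar\'e. They describe self-sustained oscillations in electrical circuits, chemical reactions and interacting populations. Let $v=(P,Q)$, where $P,Q$ are real polynomials in two variables of degree at most $d$, and let $N(v)$ be the number of limit cycles of $v$.

The second part of Hilbert's sixteenth problem asks for a bound on $N(v)$ in terms of $d$, and Smale's thirteenth problem \cite{Sm} asks whether $N(v)\le d^q$ with an absolute $q$. The finiteness of $N(v)$ is the subject of the works of Ilyashenko \cite{Il} and \'Ecalle \cite{Ec}, and an ineffective uniform bound is given in the recent preprint \cite{OA}. In the other direction, Christopher and Lloyd \cite{CL} constructed fields with $\gg d^2\log d$ limit cycles. This was recently raised to $d^{2.22}$ by Liu, Qin and Sun \cite{LQS} and to $d^4$ by Lundberg \cite{L2}.

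\subsection{Rotated vector fields}
For an angle $\vartheta$ put
\[
v_\vartheta=(P\cos\vartheta-Q\sin\vartheta,\;P\sin\vartheta+Q\cos\vartheta).
\]
Here the vectors are rotated and the points of the plane stay fixed, so the phase portrait changes with $\vartheta$. Such families were studied by Duff \cite{Du}; see also \cite[Section 4.6]{Pe}.

\subsection{Random model}
We take $\vartheta$ uniformly distributed and write
\[
M(v)=\frac1{2\pi}\int_0^{2\pi}N(v_\vartheta)\,d\vartheta .
\]
A random field $v$ is \emph{invariant} if $v_\vartheta$ has the law of $v$ for every $\vartheta$. This holds whenever $P,Q$ are independent copies of a centered Gaussian polynomial, as in the Kostlan--Shub--Smale, Kac and Weyl ensembles. It also holds when the coefficient vector of $v$ is uniform in a Euclidean ball about the origin.

\subsection{Some conventions}
All constants, including those in $\ll$, $\asymp$ and $O(\cdot)$, are absolute, and in the proofs $d$ is large. On $\C^2$ we use the Hermitian norm. Directions are points of $\C P^1$ with the spherical metric. We use four standard facts, with $j=1,2$.
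\begin{enumerate}
\item[(F1)] (Schottky.) A meromorphic function on the unit disc omitting three values at mutual spherical distance $\gg1$ has bounded spherical derivative on $|x|\le\frac12$.
\item[(F2)] (Harnack.) If $f$ is holomorphic and $0<|f|\le1$ on the unit disc, then on $|x|\le\frac12$ the function $\log(2/|f|)$ varies by a bounded factor and $|f^{(j)}|\ll|f|\log^j(2/|f|)$.
\item[(F3)] (Two constants and Cauchy.) If $f$ is holomorphic, $|f|\le b$ on $|x|<10$ and $|f|\le\omega$ on $[-3,3]$, then $|f^{(j)}|\ll\omega\log^j(2+b/\omega)$ on $[-2,2]$.
\item[(F4)] (Fourier series.) If $f$ is holomorphic and $|f|\le1$ on $|x|<R$, with period $2\pi iq$, $0<q\le R/100$, then $|f-f(0)|+q|f'|\ll e^{-R/(4q)}$ on $|x|\le R/2$.
\end{enumerate}

\subsection{The number of limit cycles and related subjects}
The probabilistic form of Hilbert's question was introduced by Brudnyi \cite{B1,B2}. He showed that a small random perturbation of a linear center has on average $O(\log d)$ limit cycles in a fixed disc. Lundberg \cite{L1} and Krishnapur, Lundberg and Nguyen \cite{KLN} found precise asymptotics for infinitesimal perturbations. Away from the perturbative regime, Lundberg \cite{L1} proved $\mathbb E N\gg d$ for the Kostlan--Shub--Smale ensemble, and raised the problem of obtaining any upper bound for the expected total number of limit cycles in that setting.

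We determine the growth exponent of the average in the worst case.

\begin{theorem}\label{thm:main}
Every planar polynomial vector field $v$ of degree at most $d$, $d\ge2$, satisfies
\[
M(v)\ll d^2\log^6d .
\]
For every large $d$ there is such a field with $M(v)\gg d^2$.
\end{theorem}

\begin{corollary}\label{cor:main}
Every invariant random field of degree at most $d$, $d\ge 2$, satisfies $\mathbb E N(v)\ll d^2\log^6d$.
\end{corollary}

\subsection{Discussion}

\subsubsection{Average vs.\ maximum}
By Markov's inequality, $N(v_\vartheta)\le d^{2+\epsilon}$ outside a set of angles of measure $O(d^{-\epsilon}\log^6d)$. Thus the superquadratic counts of \cite{LQS,L2} are destroyed by most rotations. The theorem gives no bound at an individual angle, and does not settle Smale's problem as originally posed.

\subsubsection{Universal vs.\ particular ensembles}
The exponent $2$ is optimal over all invariant ensembles. We do not claim that it is the true order for any of the classical ones, nor that the power of the logarithm is sharp.

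\subsection{On the proof of the main results}
The closed orbits of all the fields $v_\vartheta$ are level curves of a single function $\theta$, and $M(v)$ measures the variation of $\theta$ across them. Every closed orbit meets the isoclines of $v$, so we study the derivative of $\theta$ along isoclines. We embed the branches of the isoclines in a foliation along which the direction of $v$ is nearly constant. The foliation comes from a holomorphic motion of the complex branches. The derivative of $\theta$ along the leaves satisfies a linear differential equation on each cycle. Running this equation backwards shows that either the derivative is small at some crossing of an isocline, or the cycle sweeps out a definite area as $\vartheta$ varies.

The cost of this argument in one chart is a power of $\log d$ plus a term which adds up over charts by B\'ezout's theorem. It remains to cover the plane economically, although the coefficients of $v$ may involve arbitrarily many scales. For this we use a thick--thin decomposition. In the thin annuli the isoclines are either nearly radial or nearly parallel.

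\subsection{Plan of the paper}
Section \ref{sec:formula} derives the integral formulas and the differential equation. Section \ref{sec:bound} deduces the main results from two propositions, which are proved in sections \ref{sec:chart} and \ref{sec:parallel}. Appendix \ref{app:curves} treats complex curves of small total curvature, and Appendix \ref{app:motion} constructs the foliations.

\section{An integral formula for the average}\label{sec:formula}

\subsection{The angle function}
We recall Duff's basic observation. If $\vartheta'\not\equiv\vartheta\pmod\pi$, then $v_{\vartheta'}$ crosses a closed orbit of $v_\vartheta$ transversally and always in the same sense. Hence distinct closed orbits of the fields $v_\vartheta$ are disjoint. On their union define $\theta$, with values in $\R/\pi\Z$, by $\theta=\vartheta$ on the closed orbits of $v_\vartheta$.

By the variational equation, the return map of a closed orbit has nonzero derivative in $\vartheta$. By the implicit function theorem the union is open and $\theta$ is real analytic. Moreover $\nabla\theta$ vanishes on the non-hyperbolic closed orbits and nowhere else. By Sard's theorem, for almost every $\vartheta$ all closed orbits of $v_\vartheta$ are hyperbolic.

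From now on a \emph{cycle} is a hyperbolic closed orbit of some $v_\vartheta$, and $U$ is the union of all cycles. The \emph{mass} of a set $\mathcal A$ of cycles is
\[
\nu(\mathcal A)=\int_0^\pi\#\{\gamma\in\mathcal A:\theta|_\gamma=\vartheta\}\,d\vartheta .
\]
The total mass is $\pi M(v)$, and a single cycle has mass zero.

\subsection{Coarea formulas}
Work in any conformal coordinates $(x,y)$. Orient each cycle so that $\theta$ increases to its left. Let $s$ be arclength, $u=(\cos T,\sin T)$ the unit tangent, and $u^\perp=(-\sin T,\cos T)$. Then
\[
\nabla\theta=u^\perp/n,\qquad n>0 .
\]
The coarea formula gives, for $G\ge0$,
\begin{equation}\label{eq:area}
\int\Big(\int_\gamma G\,n\,ds\Big)d\nu(\gamma)=\iint_UG\,dx\,dy .
\end{equation}
For a Borel subset $X$ of a smooth curve, the area formula gives
\begin{equation}\label{eq:line}
\nu\{\gamma:\gamma\cap X\ne\emptyset\}\le\int_{X\cap U}|d\theta| .
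\end{equation}

\subsection{An equation along the cycles}
A \emph{foliated box} is a set
\[
B=\{(x,h_\eta(x)):|x|\le2L,\ \eta\in I\},
\]
where $I$ is an interval or a circle and the \emph{leaves} $y=h_\eta(x)$ are disjoint analytic graphs. We require $h_\eta$ to be $C^2$-continuous in $\eta$, and locally affine in $\eta$ off a closed countable set. Let $V=h_\eta'$ and $K=h_\eta''$, regarded as functions on $B$, and let $\xi=(1,V)$. Let $A$ be the angle of $v$ in the given coordinates, and put
\[
\Err=|K|+|\partial_\xi A|,\qquad\beta=\xi\cdot u^\perp,\qquad W=\partial_\xi\theta=\beta/n .
\]
Thus $W=d\theta/dx$ along a leaf.

We have $T=A+\theta\pmod\pi$. Differentiating $u\cdot\nabla\theta=0$ along $\xi$ gives $\nabla^2\theta(u,\xi)=-(\partial_\xi A+W)/n$. Also $u=\xi\cos T-(0,\beta)$, so $\partial_uV=K\cos T-\beta V_y$. Since $\theta_y=n^{-1}\cos T$, off the exceptional leaves we obtain
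\begin{equation}\label{eq:ode}
\frac{dW}{ds}=\frac{K\cos^2T-\partial_\xi A-W}{n}-WV_y\cos T .
\end{equation}

Mark finitely many leaves as \emph{walls}. They cut $B$ into \emph{cells}. Let $\varepsilon_j$ be the supremum of $\Err$ on the cells adjacent to the $j$th wall.

\begin{lemma}\label{lem:back}
Let $\gamma$ be a cycle with
\begin{equation}\label{eq:strain}
\int_{\gamma\cap B}V_y^2\,n\,ds\le\tfrac12 ,
\end{equation}
and let $\sigma\subset B$ be an arc of $\gamma$, possibly one full turn. Assume one of the following.
\begin{enumerate}
\item The arc ends on a wall, and $|W|>4\varepsilon_j$ wherever it meets the $j$th wall.
\item At the end of the arc, $|W|>4\sup_B\Err$.
\end{enumerate}
Then $\beta\ne0$ on $\sigma$, so that $\sigma$ crosses the leaves monotonically. Almost everywhere on $\sigma$,
\begin{equation}\label{eq:logW}
\frac{d}{ds}\log|W|\le-\frac1{4n}+V_y^2n ,
\end{equation}
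and whenever $p$ precedes $q$ on $\sigma$,
\begin{equation}\label{eq:back}
\frac1{|W(q)|}\ge\frac18\int_p^q\frac{ds}{|\beta|}.
\end{equation}
\end{lemma}

\begin{proof}
On an arc where $|W|>2\Err$, the cycle is transversal to the leaves. There \eqref{eq:ode} and $|V_y|\le1/(4n)+V_y^2n$ give \eqref{eq:logW} off a countable set. As $W$ is continuous, this may be integrated. By \eqref{eq:strain}, going backwards along such an arc $|W|$ never falls below $e^{-1/2}$ times its starting value. Since $4e^{-1/2}>2$, the inequality $|W|>2\Err$ persists on all of $\sigma$ in case (2). In case (1) it persists until the previous wall, where we start again.

Finally, $z=1/|W|$ satisfies $z'\ge1/(4|\beta|)-zV_y^2n$, which gives \eqref{eq:back}.
\end{proof}

\section{The bound for the average}\label{sec:bound}

\subsection{Isoclines}
For $a\in\R/\pi\Z$ the \emph{isocline} of level $a$ is
\[
C_a=\{z\in\C^2:P(z)\sin a=Q(z)\cos a\}.
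\]
Off the \emph{base points} $P=Q=0$, this is the set $\alpha=a$, where $\tan\alpha=Q/P$. The isoclines of levels $0,\pi/3,2\pi/3$ are \emph{principal}. Every cycle meets them, since its tangent makes a full turn.

Hyperbolic orbits persist under perturbation, so $M$ is lower semicontinuous by Fatou's lemma. We may therefore assume that $v$ is generic: there are at most $d^2$ base points, and the principal isoclines have smooth projective closures of degree $d$. The latter then holds for all but finitely many levels, and we ignore the others.

Let $\mu_a$ be the pullback of spherical area by the Gauss map of $C_a$. Its total mass is $O(d^2)$. Cut the real part of $C_a$ at its inflection points and where the tangent direction lies in $\frac\pi8\Z$. By B\'ezout's theorem this gives $O(d^2)$ \emph{elementary arcs}, each turning by at most $\pi/8$.

Let $\epsilon_0$ be the constant of Lemma \ref{lem:gauss}. Let $\Omega\subset\C^2$ be a ball, or a shell $r_1<|z-c|<r_2$, with real center. It is \emph{admissible} if it contains no base point and the three principal measures $\mu_a$ give it total mass at most $\epsilon_0$. A component $Y$ of $C_a\cap\Omega$ is \emph{good} if $\mu_a(Y)\le\epsilon_0$, and \emph{bad} otherwise. Let $b(a,\Omega)$ be the number of bad components plus the number of elementary arcs meeting them. The \emph{weight} of $\Omega$ is
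\[
w(\Omega)=\int_0^\pi b(a,\Omega)\,da+\kappa(\Omega),
\]
where $\kappa(\Omega)$ is the total absolute curvature of the real principal isoclines in $\Omega$.

\begin{lemma}\label{lem:budget}
If each member of a family of such domains meets $O(1)$ others, then $\sum w(\Omega)\ll d^2$.
\end{lemma}

\begin{proof}
Splitting the family into $O(1)$ subfamilies, we may assume the domains disjoint. Then $\sum\kappa(\Omega)\ll d^2$. For fixed $a$ there are $O(d^2)$ bad components in all. Form the bipartite graph joining each of them to the elementary arcs that it meets.

Divide the projective curve by complex conjugation and cap the boundary circles with discs. This gives a closed surface of Euler characteristic at least $-d^2$, and the graph embeds in it. Indeed, the images of the bad components with real points are disjoint, and each has connected interior. In each we draw a star ending on the relevant arcs. The ends lying on one elementary arc are joined to a vertex in the cap just beside that arc. By Euler's inequality the graph has $O(d^2)$ edges.
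\end{proof}

\subsection{Charts}
A \emph{flat chart} is a system of coordinates $(x,y)$ obtained by a real similarity. For it we set $L=1$ and $I=[-5,5]$, and its \emph{core} is $|x|,|y|\le1$. A \emph{round chart} is given by
\[
z=c+e^{t+x}(\cos y,\sin y),
\]
together with a number $L\ge3\log d$. For it $I=\R/2\pi\Z$, and its core is $|x|\le L$. Both kinds are conformal, and both extend to complex $x,y$. Up to a constant, $A=\alpha$ in a flat chart and $A=\alpha-y$ in a round one.

Each chart comes with an admissible domain $\Omega$ and an integer $m\ge d^2$; unless stated otherwise $m=d^2$. A flat chart may also carry $O(1)$ \emph{rails}. These are lines $y=\mathrm{const}\in I$ whose complexifications, within $\Omega$, miss the principal isoclines, and along each of which $\alpha$ varies there by less than $1/m$.

Let $C_1$ be the constant of Lemma \ref{lem:foliation}, and put
\[
\Pi=\{(x,y)\in\C^2:|x|<C_1L,\ \dist(y,I)<5\}.
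\]
The chart is \emph{adapted} if $\Pi\subset\Omega$ and the following holds for every isocline missing the rails in $\Omega$. Each point of $\Pi$ on a good component lies on a holomorphic graph $y=h(x)$, $|x|<2C_1L$, contained in that component, with $|h-h(0)|\le1$.

\begin{proposition}[Key Proposition]\label{prop:chart}
In an adapted chart, the cycles which meet a principal isocline or a rail in the core have mass
\[
\ll w(\Omega)\log d+\log^3d .
\]
For a round chart with $L\ge d^2$, the term $\log^3d$ may be replaced by $L^{-1/2}$.
\end{proposition}

The next two lemmas supply adapted charts. They are proved in Appendix \ref{app:curves}.

\begin{lemma}\label{lem:flat}
There is $\lambda>0$ such that every admissible ball $B(p,\rho)$ has an adapted flat chart centered at $p$ with unit of length $\lambda\rho$. If parallel lines within $5\lambda\rho$ of $p$ satisfy the conditions for rails, they may be taken as its rails.
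\end{lemma}

A point $z$ of a complex curve is \emph{radial} if its tangent line makes an angle less than $\eta_*$ with $z$, where $\eta_*$ is a small absolute constant.

\begin{lemma}\label{lem:dichotomy}
There is $c_0>0$ with the following property. Let $\Omega=\{|\log|z|-t|<D/2\}$ be admissible, with $L=c_0D\ge3\log d$. Then at least one of the following holds on $\{|\log|z|-t|\le L\}$.
\begin{enumerate}
\item[(R)] All points of good components are radial, and the round chart with parameters $t,L$ is adapted.
\item[(P)] All tangents to the principal isoclines are within $e^{-c_0D}$ of one real direction.
\end{enumerate}
\end{lemma}

\subsection{Thick and thin parts}
Balls and shells form a family of finite VC dimension. By the $\epsilon$-net theorem \cite{HW}, some set $S$ of $O(d^2\log d)$ points meets each of them whose principal mass exceeds $\epsilon_0$. Add the base points to $S$. Let $S'\subset\R^2$ consist of the points
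\[
\operatorname{Re}z\quad\text{and}\quad\operatorname{Re}z+(|\operatorname{Im}z|,0),\qquad z\in S,
\]
together with two arbitrary points. For real $c$, the number $|z-c|$ is within a factor $3$ of the larger of the distances from $c$ to the two points coming from $z$. Put $\rho(p)=\dist(p,S')$. The ball $\Omega(p)=B(p,\rho(p)/2)$ is admissible.

Consider the maximal annuli $r_1<|p-c|<r_2$ free of $S'$, with $c\in S'$ and $r_2>10^4r_1$. We allow $r_1=0$ or $r_2=\infty$. The subsets of $S'$ which they enclose are pairwise nested or disjoint, so there are at most $2|S'|$ such subsets. Choose one annulus for each, and call
\[
100r_1<|p-c|<r_2/100
\]
a \emph{neck}. The corresponding complex shells are admissible and pairwise disjoint. In a neck we take $c$ as the origin, so that $\rho(p)\asymp|p|$. We write $t=\log|p|$, and let the \emph{depth} $D(t)$ be the distance from $t$ to the ends of its range.

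\begin{lemma}\label{lem:thick}
The points outside $S'$ and the necks are covered by the cores of $O(d^2\log d)$ adapted flat charts, whose domains $\Omega(p)$ each meet $O(1)$ others.
\end{lemma}

\begin{proof}
Take a maximal set of such points $p$ for which the discs of radius $\lambda\rho(p)/10$ are disjoint. The cores cover, and the overlap is bounded since $\rho$ is $1$-Lipschitz. Let $c\in S'$ be nearest to $p$. As $p$ is in no neck, some $c'\in S'$ has $|c'-c|\asymp\rho(p)$. Comparing with $\C\setminus\{c,c'\}$, as in \cite{BP}, the hyperbolic density of $\C\setminus S'$ is $\gg1/\rho(p)$ on the disc about $p$. So each disc has hyperbolic area $\gg1$, while the total area is $2\pi(|S'|-1)$.
\end{proof}

For an interval $Z$ of values of $t$ in a neck put
\[
\Theta(t)=d^3\big(2+\dist(t,\partial Z)\big)^3 .
\]
We call $Z$ a \emph{parallel zone} if there is a real direction such that, for all $t\in Z$, the tangents to the complex principal isoclines on $|z|=e^t$ are within $\Theta(t)^{-100}$ of it.

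\begin{proposition}\label{prop:parallel}
The cycles which meet a principal isocline in a parallel zone have mass
\[
\ll\log^4d+\log d\sum w(\Omega(p)),
\]
the sum being over a set of points $p$ of the zone, with $O(1)$ points for each unit interval of $t$.
\end{proposition}

\begin{lemma}\label{lem:deep}
The part of a neck of depth at least $d^3$ is a union of at most four intervals. Each is either a parallel zone, or consists of values of $t$ at which \textup{(R)} holds with $D=D(t)$.
\end{lemma}

This lemma is also proved in Appendix \ref{app:curves}.

\subsection{Concluding the proofs}
\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:chart} and \ref{prop:parallel}]
We classify the cycles by the place where they meet a principal isocline. Those through $S'$ have mass zero. Outside the necks we use Lemma \ref{lem:thick}. Each of the $O(d^2\log d)$ necks is divided into three parts, with $C$ a large constant.

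The part $D\le C\log d$ is covered by $O(\log d)$ flat cores.

The part $C\log d\le D\le d^3$ is covered by $O(\log d)$ intervals $[t-c_0D(t),t+c_0D(t)]$, with $O(1)$ of them for each dyadic range of depth. In case (R) we apply Proposition \ref{prop:chart}. In case (P) the interval is a parallel zone, and we apply Proposition \ref{prop:parallel}.

The part $D\ge d^3$ consists of $O(1)$ parallel zones and of a set covered in the same way by round cores with $L\ge d^2$. Over these $\sum L^{-1/2}\ll1$.

Apart from the weights, each neck contributes $O(\log^5d)$. Each ball used meets $O(1)$ other balls, and each shell meets $O(1)$ other shells. By Lemma \ref{lem:budget} the weights contribute $O(d^2\log d)$. Hence $M(v)\ll d^2\log^6d$.

For the lower bound, fix a $\Z^2$-periodic trigonometric vector field with a hyperbolic limit cycle inside the unit square. Its Taylor polynomial $v$ of degree $d$ approximates it in $C^1$, with error $o(1)$, on a disc of radius $cd$. The $\gg d^2$ translates of the limit cycle in this disc persist for $v_\vartheta$ whenever $|\vartheta|$ is less than a fixed constant.
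\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By invariance and Fubini's theorem, almost surely all closed orbits are hyperbolic, and $\mathbb E N(v)=\mathbb E M(v)$.
\end{proof}

\section{Proof of Proposition \ref{prop:chart}}\label{sec:chart}

\subsection{The foliation}
The following lemma is proved in Appendix \ref{app:motion}. In a round chart, everything in it is $2\pi$-periodic in $y$ and is counted modulo $2\pi$.

\begin{lemma}\label{lem:foliation}
Given a large constant $C_2$, there is $C_1$ with the following property. Let $\G$ be a conjugation invariant family of at most $N_0$ disjoint holomorphic graphs over $|x|<C_1L$, with $|h-h(0)|\le1$ and $|\operatorname{Im}h|\le12$. Then there is a foliated box whose leaves $h_\eta$, $\eta\in I$, are holomorphic on $|x|<C_2L$, with $h_\eta(0)=\eta$ and $|h_\eta-\eta|\le1$. On this disc each leaf either belongs to $\G$ or misses all its members. Moreover:
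\begin{enumerate}
\item[(a)] At a point of the box within vertical distance $g\ll1$ of a real $h\in\G$,
\[
L|V-h'|+L^2|K-h''|\ll g\log^2(2+1/g).
\]
\item[(b)] Over a part of the box whose vertical sections have length at most $g\ll 1$,
\[
\iint V_y^2\ll L^{-1}g\log^2(2+N_0/g).
\]
\item[(c)] If $|h-h(0)|\le\zeta\le1/(10N_0)$ for all $h\in\G$, we may also arrange that
\[
|h_\eta-\eta|+L|V|+L^2|K|\ll N_0\zeta,\qquad\iint V_y^2\ll L^{-1}N_0\zeta\log^2(1/\zeta).
\]
\end{enumerate}
\end{lemma}

Consider an adapted chart. Take $m$ equally spaced \emph{auxiliary} levels in $\R/\pi\Z$. By averaging over their position we may assume that they are not principal and that
\begin{equation}\label{eq:levels}
\frac1m\sum_ab(a,\Omega)\ll w(\Omega).
\end{equation}
Discard the $O(1)$ auxiliary levels attained on the rails. Let $\G$ consist of the rails and of all the graphs through $\Pi$ in good components of the principal and the remaining auxiliary isoclines. They are disjoint, since $\Omega$ contains no base point, and we may take $N_0\asymp md$.

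Apply Lemma \ref{lem:foliation}. As walls take the leaves which are rails or lie in principal isoclines. There are $O(d)$ walls, and they contain all the real points of the principal isoclines in the core.

\begin{lemma}\label{lem:drift}
We have
\[
\sum_{\text{\rm cells}}L\sup|\partial_\xi\alpha|\ll\big(w(\Omega)+d/m\big)\log d .
\]
\end{lemma}

\begin{proof}
Prolong the cells to $|x|\le3L$. Let $n_i$ be the number of auxiliary levels which are discarded or have a bad component meeting the $i$th cell. Let $n_*$ be the number which are discarded or have any bad component. Put
\[
\omega_i=(1+n_i)/m,\qquad\omega_*=(1+n_*)/m .
\]

An elementary arc of a retained level cannot cross a wall over $|x|<10L$, and it meets at most two cells. Indeed, in a flat chart its subarc between two points of the prolonged box stays in $|x|<10$. In a round chart, cut it by the line through the center perpendicular to its mean direction. On each half, followed away from this line, the distance to the center never falls to half an earlier value. So again the subarc between two points of one half in $|x|\le3L$ stays in $|x|<10L$. By \eqref{eq:levels},
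\begin{equation}\label{eq:omega}
\omega_*+\sum_i\omega_i\ll w(\Omega)+d/m .
\end{equation}

Take a leaf of the $i$th cell which is not in $\G$. Its complexification meets the retained isoclines only in bad components, and misses the principal ones. By (F1), with $C_2$ large, $\alpha$ is holomorphic and bounded on it for $|x|<10L$. In fact
\[
|\alpha-\alpha(0)|\ll\omega_*\qquad(|x|<10L).
\]
To see this when $\omega_*$ is small, note that each of the intervals $\alpha(0)\pm[\pi\omega_*,2\pi\omega_*]$ contains an omitted auxiliary level. Apply (F1), after a M\"obius normalization, to these two levels and a distant principal one.

On the real segment $|x|\le3L$ at most $n_i$ auxiliary levels are attained, so $|\alpha-\alpha(0)|\ll\omega_i$ there. By (F3),
\[
L|\partial_\xi\alpha|\ll\omega_i\log(2+\omega_*/\omega_i)\ll(\omega_i+\omega_*/d)\log d\qquad(|x|\le2L).
\]
This extends to the remaining leaves by continuity. Now sum over $i$ and use \eqref{eq:omega}.
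\end{proof}

\subsection{The mass in one box}
\begin{lemma}\label{lem:box}
Let $0<\delta<\frac12$ and $E=\iint_BV_y^2$. The cycles which meet a wall in the core have mass
\[
\ll\sum_jL\varepsilon_j+d\delta+E+(LE)^{1/2}+L^{-1}\log^2(1/\delta).
\]
\end{lemma}

\begin{proof}
Remove the cycles which meet the $j$th wall, for some $j$, at a point where $|W|\le4\varepsilon_j+\delta/L$. Remove also those violating \eqref{eq:strain}. By \eqref{eq:line} and \eqref{eq:area} this costs the first three terms. Let $\gamma$ be a remaining cycle, meeting a wall at a point $p$ of the core.

Suppose that $\gamma$ has length less than $L$. Then $\gamma\subset B$, and by Lemma \ref{lem:back} it crosses the leaves monotonically. So the chart is round and $\gamma$ has length at least $2\pi$. Integrating \eqref{eq:logW} and using the Cauchy--Schwarz inequality,
\[
\pi^2\le\int_\gamma n\,ds\cdot\int_\gamma V_y^2n\,ds .
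\]
By \eqref{eq:area} and Cauchy--Schwarz again, these cycles have mass $\ll(LE)^{1/2}$.

Otherwise, apply Lemma \ref{lem:back} to the arc of length $L$ ending at $p$. Let $J(s)$ be the integral of $|\beta|$ over its final subarc of length $s$. Clearly $J(L)\ll L$. Since $|W(p)|>\delta/L$, \eqref{eq:back} gives $J(L/2)\gg\delta L$. Hence there are $\ell\asymp L/\log(1/\delta)$ and $s\in[L/2,L-\ell]$ with $J(s+\ell)\le2J(s)$. Applying \eqref{eq:back} once more,
\[
\frac1{|W|}\ge\frac{\ell^2}{8J(s)}
\]
on the final subarc of length $s$. As $n=|\beta|/|W|$, the integral of $n$ over that subarc is at least $\ell^2/8$. By \eqref{eq:area}, these cycles have mass $\ll L/\ell^2$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:chart}}
In a flat chart $\Err=|K|+|\partial_\xi\alpha|$, and in a round one $\Err\le|K|+|V|+|\partial_\xi\alpha|$. Lemma \ref{lem:drift} deals with $\partial_\xi\alpha$.

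For the first assertion take $m=d^2$ and $\delta=1/d$. By Lemma \ref{lem:foliation}(b), $E\ll L^{-1}\log^2d$. Let $\kappa_j$ be the total absolute curvature, in the original plane, of the $j$th wall $y=h(x)$ over $|x|\le4L$. Then $\sum\kappa_j\le w(\Omega)$.

In a flat chart $h'$ varies by $O(\kappa_j)$ on $[-3,3]$. In a round chart, the wall starts at $x=-4L$ and its direction varies by at most $\kappa_j$. So its polar angle $h$ varies by $O(\kappa_j+e^{-L})$ on $[-3L,3L]$. By (F3) and $L\ge3\log d$ in the round case, the quantities $|h''|$ and $L(|h'|+|h''|)$, respectively, are
\[
\ll(\kappa_j+d^{-3})\log d .
\]

Next let $g_i(x)$ be the width of a cell between two walls. By (F2), $L|g_i'|\ll g_i\log(2+1/g_i)$. Hence $\sup g_i$ is $\ll d^{-2}$ plus $\log d$ times the mean of $g_i$, and so $\sum\sup g_i\ll\log d$. The same holds after including the at most two extreme cells. By Lemma \ref{lem:foliation}(a), passing from the walls to the adjacent cells costs $O(\log^3d)$ in all. Thus
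\[
\sum_jL\varepsilon_j\ll w(\Omega)\log d+\log^3d ,
\]
and Lemma \ref{lem:box} gives the first assertion.

For the second take $m=\lceil L^2\rceil$ and $\delta=L^{-2}$. An isocline has at most $2d$ points for each value of $e^x$. So each $h\in\G$ has a period $2\pi iq$ with $q\le2d$, and by (F4)
\[
|h-h(0)|\ll e^{-cL/d}\le e^{-c\sqrt L}\qquad(|x|<C_1L).
\]
By Lemma \ref{lem:foliation}(c) we may assume that $|V|$, $|K|$ and $E$ are $O(L^{-10})$. Lemmas \ref{lem:drift} and \ref{lem:box} finish the proof.\qed

\section{Proof of Proposition \ref{prop:parallel}}\label{sec:parallel}

\subsection{On the proof}
A zone may contain arbitrarily many scales, so we cannot pay $\log^3d$ for each. We remove sets of cycles of summable mass. We then show that any other cycle which meets a principal isocline must, when followed backwards, descend to the inner end of the zone.

Take the direction of the zone as the $x$-axis, and measure lengths in the original plane. Let $Z_k$ be the part of $Z$ at distance at least $kC\log d$ from $\partial Z$, with $C$ large. The set $Z\setminus Z_2$ is covered by $O(\log d)$ flat cores, to which Proposition \ref{prop:chart} applies. It remains to treat $Z_2$.

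Starting from a radius in $Z_1$, multiplication by a factor between $\Theta^{-30}$ and $\Theta^{30}$ keeps us in $Z$ and changes $\Theta$ by a bounded factor. We therefore write simply $\Theta$ for its local value. Note that $\Theta\ge d^3$, and that $\sum d/\Theta\ll1$ over the unit intervals of $Z$.

\subsection{Two kinds of boxes}
Choose radii $r_0<r_1<\cdots$ spanning $Z_1$, with $r_{i+1}\asymp\Theta r_i$. If $Z$ is unbounded below, the sequence has no first term.

By continuation, a complex point of a principal isocline with $|y|\ge r_i/4$ and $|x|,|y|\le r_i\Theta^{21}$ lies on a graph over $|x|\le r_i\Theta^{21}$ of slope $O(\Theta^{-100})$. The principal isoclines meet $x=0$ in at most $3d$ points. Choose $y_i\in[r_i,2r_i]$ with $\pm y_i$ at distance $\gg r_i/d$ from them. The complex discs
\[
y=\pm y_i,\qquad|x|\le r_i\Theta^{21}
\]
then miss the principal isoclines. By (F1), $\alpha$ varies by $O(\Theta^{-9})$ on their parts $|x|\le r_i\Theta^{12}$. Let $\Lambda_i$ be the pair of real segments $y=\pm y_i$, $|x|\le r_i\Theta^{10}$.

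\subsubsection*{Wide boxes}
In the flat coordinates with unit $r_i\Theta^{20}$, let $\G$ consist of the lines $y=\pm y_i,\pm y_{i+1}$ and of the above graphs with $r_i/3\le|h(0)|\le11r_i\Theta^{20}$. Apply Lemma \ref{lem:foliation}(c) with $N_0\asymp d$ and $\zeta=\Theta^{-99}$. Let $B_i^\pm$ be the parts $\pm y\ge y_i$ of the resulting box.

The complex leaves of $B_i^\pm$ stay in $|y|\ge r_i/2$, so each lies in a principal isocline or misses all three. By (F1),
\begin{equation}\label{eq:wide}
\Err\ll\frac1{r_i\Theta^{20}}\ \text{ on }B_i^\pm,\qquad\iint_{B_i^\pm}V_y^2\ll\Theta^{-1}.
\end{equation}

\subsubsection*{Narrow boxes}
Choose points $p_0$ of the $x$-axis in $Z_1$, with spacing about $\lambda|p_0|/100$. Put $r=|p_0|$ and choose $i$ with $r\Theta^{-4}\le y_i\le r\Theta^{-2}$, omitting $p_0$ if there is none. By Lemma \ref{lem:flat}, $\Omega(p_0)$ has an adapted flat chart with $m=\lceil\Theta^2\rceil$, whose rails are the $O(1)$ lines $y=\pm y_j$ with $r\Theta^{-11}\le y_j\le y_i$.

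Foliate it as in section \ref{sec:chart}, and keep only the part $|y|\le y_i$. In the units of this chart its width is $O(\Theta^{-2})$. Lemma \ref{lem:foliation}(a), applied to a rail, Lemma \ref{lem:foliation}(b) and Lemma \ref{lem:drift} give, in these units,
\begin{equation}\label{eq:narrow}
|V|\ll\frac{\log^2\Theta}{\Theta^2},\qquad\sum_j\varepsilon_j\ll w(\Omega(p_0))\log d+\frac1\Theta,\qquad\iint V_y^2\ll\frac1\Theta .
\end{equation}

\subsection{The descent}
A \emph{crossing} is a point of a cycle, in $Z_1$, which lies on a principal isocline or on some $\Lambda_i$. At a crossing $W$ is $d\theta/dx$ along that curve, whichever box is used. Remove the cycles which
\begin{enumerate}
\item have a crossing $p$ with $|W(p)|\le1/(\Theta|p|)$;
\item violate \eqref{eq:strain} in a wide or narrow box;
\item meet the $j$th wall of a narrow box at a point where $|W|\le4\varepsilon_j$;
\item meet $\Lambda_0$ or, if $Z$ is unbounded below, pass through the origin.
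\end{enumerate}
By Crofton's formula the curves in (1) have length $O(dr)$ in $r\le|p|\le2r$, so (1) costs $O(1)$ by \eqref{eq:line}. The costs of (2) and (3) are bounded by \eqref{eq:area}, \eqref{eq:line}, \eqref{eq:wide} and \eqref{eq:narrow}. For (4), cover $\Lambda_0$ by $O(\log d)$ flat cores having it as a rail, and use Proposition \ref{prop:chart}. The total is within the bound of Proposition \ref{prop:parallel}. Let $\gamma$ be a cycle which has not been removed.

\smallskip
\emph{Claim 1. If $p$ is a crossing of $\gamma$ with $|y(p)|\ge y_{i+1}$ and $|p|\le r_i\Theta^8$, then $\gamma$, followed backwards from $p$, crosses the leaves of $B_i^\pm$ towards the axis and reaches $\Lambda_i$.}

By (1) and \eqref{eq:wide}, the second case of Lemma \ref{lem:back} applies. So the backward arc in $B_i^\pm$ crosses the leaves monotonically, and by \eqref{eq:back} its length is $\ll\Theta|p|\le r_i\Theta^9$. It can therefore leave the box only through $\Lambda_i$.

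\smallskip
\emph{Claim 2. The cycle $\gamma$ has no crossing $p$ with $|y(p)|\le|p|\Theta^{-5}$ lying in $Z_2$ or on some $\Lambda_j$ other than the first.}

Such a $p$ lies on a wall in the core of a narrow box $|y|\le y_i$, and $y_{i-1}$ is defined. The first case of Lemma \ref{lem:back} applies. Since $\beta\,ds=V\,dx-dy$ has constant sign, \eqref{eq:narrow} shows that
\[
\int|\beta|\,ds\ll|p|\Theta^{-2}\log^2\Theta
\]
on any backward arc in the box of length at most the unit of the chart. If the arc attained that length, \eqref{eq:back} would give $1/|W(p)|\gg|p|\Theta^2/\log^2\Theta$, contrary to (1). So the backward arc reaches $\Lambda_i$ at a point $p'$, moving away from the axis. But $|p'|\ll r_{i-1}\Theta^5$, and Claim 1 says that at $p'$ it moves towards the axis. This contradiction proves the claim.

\smallskip
Suppose now that $\gamma$ has a crossing $p$ in $Z_2$. By Claim 2, $|y(p)|>|p|\Theta^{-5}$. If $i$ is maximal with $y_{i+1}\le|y(p)|$, then $|p|\ll r_i\Theta^7$, and Claim 1 gives a crossing on $\Lambda_i$. Repeating the argument, $\gamma$ meets $\Lambda_{i-1},\Lambda_{i-2},\dots$. So it meets $\Lambda_0$ or contains the origin, contrary to (4). Hence every cycle with a crossing in $Z_2$ has been removed.\qed

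\appendix

\section{Estimates for curves of small total curvature}\label{app:curves}

Let $g$ denote the Gauss map. In a ball we use the metric $|dz|$, and in a shell about the origin the metric $|dz|/|z|$.

We shall use the following parametrization. Suppose that $g$ varies by less than a small constant on the intrinsic ball of radius $R$ about a point $z_1$ of an isocline. Choose a unit linear form $\ell$ with $|\ell|\gg1$ on the unit tangent at $z_1$ and, in a shell, also on $z_1/|z_1|$. Then $|dz|\ll|d\ell|$ on the curve. So there is a holomorphic map $z(\tau)$, $|\tau|<cR$, into the curve, with $z(0)=z_1$ and
\begin{equation}\label{eq:param}
\ell(z(\tau))=\ell(z_1)+\tau\ \text{ (ball)},\qquad\ell(z(\tau))=\ell(z_1)e^\tau\ \text{ (shell)}.
\end{equation}
Its speed is $\ll1$ everywhere and $\gg1$ at $\tau=0$. In a shell it is injective unless it has a period $2\pi iq$ with $q\in\mathbb N$.

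The next lemma is a version of the small curvature estimate of Choi and Schoen \cite{CS}, proved by the same choice of a maximizing point.

\begin{lemma}\label{lem:gauss}
There is $\epsilon_0>0$ such that at a point of a good component at distance $D$ from $\partial\Omega$ we have $|\nabla g|\ll1/D$. In a shell, if $D\ge d^2$, then $|\nabla g|\ll e^{-cD/d}$.
\end{lemma}

\begin{proof}
On the compact intrinsic ball of radius $D/2$ about the point, let $z_1$ maximize $|\nabla g|\cdot(D/2-\text{distance to the center})$. Suppose the maximum exceeds $2$, and put $k=|\nabla g(z_1)|$. Then $|\nabla g|\le2k$ within distance $1/k$ of $z_1$. So \eqref{eq:param} is defined on a disc of radius $R\asymp1/k$, on which $g$ is a bounded holomorphic function, in a suitable affine coordinate, with $|g'(0)|\gg1/R$.

By (F4), any period $2\pi iq$ has $q\gg R$. Thus $z(\tau)$ is injective on a disc of radius $\gg R$. The image of that disc under $g$ has area $\gg1$, counted with multiplicity. For small $\epsilon_0$ this is a contradiction.

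Consequently \eqref{eq:param} is defined about the original point for $|\tau|<cD$. The curve has at most $d$ points for each value of $\ell$. So in a shell with $D\ge d^2$ there is a period with $q\le d$, and (F4) gives the second assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Let $\lambda'$ be small. By Lemma \ref{lem:gauss}, near each of its points in $B(p,\lambda'\rho)$ a good component is a graph over a disc of radius $c\rho$ in the tangent line, with second derivative $O(1/\rho)$. Consider these sheets for the isoclines missing the rails, together with the rails themselves.

Two of them never cross. By Rouch\'e's theorem, their tangents in $B(p,\lambda'\rho)$ make an angle $O(\sqrt{\lambda'})$. The family is conjugation invariant, so all these tangents are within $O(\sqrt{\lambda'})$ of one real direction, which we take to be that of the rails if there are any. Choose it as the $x$-axis, and take $\lambda'$ and then $\lambda/\lambda'$ small in terms of $C_1$.
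\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dichotomy}]
We choose small constants $c_1,c_2,c_0$, in this order.

Suppose first that all points of good components with $|\log|z|-t|\le c_2D/2$ are radial. Start at such a point in $\Pi$. Within intrinsic distance $O(C_1L)$ the tangent direction changes by $O(C_1c_0)$, by Lemma \ref{lem:gauss}. Hence $y$ changes by $O(\eta_*+C_1c_0)$, and $|dx|\asymp|dz|/|z|$ on the curve. So the curve continues as a graph over $|x|<2C_1L$, and (R) holds.

Now let $z_0$ be a non-radial point of a good component, at distance $\gg D$ from $\partial\Omega$. Take unitary coordinates $(X,Y)$ with the $X$-axis parallel to the tangent at $z_0$. Within intrinsic distance $cD$ the slope is less than $\eta_*/100$. Continuing the curve over rays from $X(z_0)$, we have $|z|\gg|z_0|+|X-X(z_0)|$, so the intrinsic distance grows logarithmically. Thus
\begin{equation}\label{eq:disc}
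\text{$z_0$ lies on a graph $Y=H(X)$, $|X|<|z_0|e^{c_1D}$, with $|H'|\le\eta_*/100$.}
\end{equation}

Suppose that such a $z_0$ has $|\log|z_0|-t|\le c_2D/2$, and rescale so that $|z_0|=1$. Put $R=c_1D/10$ and $f=Y-H(X)$. Then $|f(0)|\asymp1$, and $H'=O(e^{-8R})$ for $|X|\le e^{2R}$ by the Schwarz lemma. Let $z_1$ be a point of a principal isocline with $|\log|z_1||\le c_2D$, and take \eqref{eq:param} on $|\tau|<R$. There $|z(\tau)|\le e^{2R}$. We claim that along the isocline
\begin{equation}\label{eq:df}
|df|\ll e^{-cR}|dz|\qquad\text{at }z_1 .
\end{equation}
Since isoclines do not cross in $\Omega$, either $f(z(\tau))$ vanishes identically, and \eqref{eq:df} is trivial, or it has no zeros. In the latter situation there are two cases.

If $z(-R/2)$ is radial, then $|z(-R/2)|\ll|\ell(z(-R/2))|$. It follows that $|z(\tau)|\ll e^{-R/4}$ on $|\tau+R/2|<R/8$. The function $\log(f(z(\tau))/f(0))$ is $O(e^{-R/4})$ on that disc, and has real part at most $3R$ on $|\tau|<R$. By the Borel--Carath\'eodory and two constants theorems it is $O(e^{-cR})$ on $|\tau|<1$. This gives \eqref{eq:df} if $c_2$ is small.

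If $z(-R/2)$ is not radial, then by \eqref{eq:disc} it lies on a graph over a disc of radius $e^{8R}$, and this graph contains $z_1$. On it $0<|f|\ll e^{8R}$, while $|f(z_1)|\ll e^{c_2D}$. Now (F2) gives \eqref{eq:df}.

By \eqref{eq:df}, all the tangents in question are within $O(e^{-cR})$ of the $X$-axis. By conjugation invariance they are equally close to a real direction, which is (P).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:deep}]
Let $\Dir(t)$ be the set of tangent directions of the principal isoclines on $|z|=e^t$. These curves are connected and unbounded, so $\{t:\Dir(t)=\emptyset\}$ is an initial interval. Its part of depth at least $d^3$ is trivially a parallel zone.

On the remaining interval, for $|t-t'|\le1$ the Hausdorff distance between $\Dir(t)$ and $\Dir(t')$ is $O(e^{-cD/d})$. This is clear if (P) holds at $t$. If (R) holds, each point on one sphere is joined to the other sphere by a path of bounded length in its isocline, and we use Lemma \ref{lem:gauss}.

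Let $\Dir_*$ be the value of $\Dir$ at the deepest point of this interval, or its limit if the depth is unbounded. Summing, $\Dir(t)$ is within $O(de^{-cD/d})=O(e^{-\sqrt D})$ of $\Dir_*$, where $D=D(t)\ge d^3$. The set where $\operatorname{diam}\Dir_*\le D^{-600}$ consists of at most two intervals. They are parallel zones, since $\Theta\le D^5$ there and $\Dir_*$ is conjugation invariant. On the complementary interval (P) is impossible, so (R) holds.
\end{proof}

\section{Holomorphic motions}\label{app:motion}

A holomorphic motion of a set $X\subset\widehat\C$ over a disc is a family of injections $X\to\widehat\C$, holomorphic in the parameter and equal to the identity at the center. We use the theorem of Bers and Royden \cite[Theorem 3]{BR}. It states that if $X$ has at least four points, then over the disc of one third the radius the motion has a unique extension to $\widehat\C$ whose Beltrami coefficient is harmonic on each component of $\widehat\C\setminus\overline X$. Harmonicity is preserved by translations and by complex conjugation. By uniqueness, the extension inherits these symmetries from the given motion.

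\begin{proof}[Proof of Lemma \ref{lem:foliation}]
The graphs of $\G$, the constants $2\pi j\pm20i$ ($j\in\Z$) and $\infty$ form a holomorphic motion. Let $H(x,\eta)$ be its extension. It is real for real $x,\eta$, and in a round chart it commutes with translation by $2\pi$. By (F1), $|H(x,\eta)-\eta|\le1$ for $\eta\in I$ and $|x|<C_2L$, if $C_1$ is large.

Let $X_0=\{h(0):h\in\G\}$. Divide $I\setminus X_0$ into intervals $[\eta_i,\eta_i']$ of length comparable to, and at most a quarter of, the smaller of $1$ and their distance to $X_0$. Set $h_\eta=H(\cdot,\eta)$ at the endpoints and on $X_0\cap I$, and interpolate linearly in $\eta$ on each interval. For $h\in\G$ the ratio
\[
\frac{h_{\eta_i'}-h_{\eta_i}}{h-h_{\eta_i}}
\]
omits $0,1,\infty$ and has modulus at most $\frac14$ at $x=0$. By (F1) its modulus is at most $\frac12$ for $|x|<C_2L$. So the interpolated leaves miss $h$.

(a) For the leaves $H(\cdot,\eta)$ this is (F2), applied to their difference with $h$. An interpolated leaf is a convex combination of two such leaves. By the bound on the ratio, their distances from $h$ are comparable to its own.

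(b) Let $\Delta_i=h_{\eta_i'}-h_{\eta_i}$. Between these two leaves, (F2) gives
\[
L|V_y|=L|\Delta_i'|/\Delta_i\ll\log(2+1/\Delta_i).
\]
Moreover $\log(2+1/\Delta_i(x))\asymp\log(2+1/\Delta_i(0))$. Hence for each $x$ and $k\ge1$ there are $O(N_0k)$ indices with $\Delta_i(x)\asymp2^{-k}$. In a vertical section of length at most $g$, the strips with $\Delta_i\ge(g/N_0)^2$ contribute $O(g\log^2(2+N_0/g))$ to $\int L^2V_y^2\,dy$. The others contribute $\ll\sum N_0k^32^{-k}$, summed over $2^{-k}\ll(g/N_0)^2$, which satisfies the same bound. Now integrate in $x$.

(c) Add to the motion all the constants at distance at least $2\zeta$ from $X_0$. The components of the complement of this set of constants have diameter at most $4N_0\zeta$, and each is preserved by the motion. This gives the first bound, by Cauchy's estimate. Also $V_y=0$ outside a set with vertical sections of length $O(N_0\zeta)$, so the second bound follows from (b).
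\end{proof}

\end{document}
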